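# The Second Uniform Indiscernible and Locally Woodin Cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** If every subset of $\omega_1$ has a sharp and the second uniform indiscernible is $\aleph_2$, then boldface $\Pi^1_2$ determinacy holds. Moreover, for each $n$ there is an inner model with $n$ cardinals $\delta$ that are Woodin in $L(V_\delta)$ and a measurable cardinal above them.

## 1. Introduction and Definitions.

Except in 4.2(iii), the ambient theory is ZFC + "every subset of $\omega_1$ has a sharp".

Hjorth [2] proved that the Martin–Solovay tree constructs only countably many reals when $u_2=\aleph_2$. He pointed out that this obstructs forcing $u_2=\aleph_2$ over the canonical models below $\Pi^1_2$ determinacy. The equality is consistent: Steel and Van Wesep [10] obtained it from strong determinacy hypotheses, and Woodin [12] from a Woodin cardinal with a measurable above it. The best lower bound in print is a strong cardinal, due to Steel and Welch [11].

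We show that $u_2=\aleph_2$ implies boldface $\Pi^1_2$ determinacy, and that its strength goes well beyond one Woodin cardinal. It yields inner models with any finite number of the locally Woodin cardinals defined below. One such cardinal that is also inaccessible, together with a sharp, is enough for the known consistency proof (see 4.3).

Several ingredients are borrowed. Lemma 2.1 is the argument of [2, Theorem 2.1]. Measuring $u_2$ by the mouse order comes from the proof of $\Sigma^1_3$ correctness in [7, §7], which uses an idea of Hjorth. The local core models are handled as in [5, §3], and the final contradiction follows the pattern of [7, §7] and [1]. The main new steps are 3.3–3.5 and the induction in 4.1.

**1.1. Definition:** A cardinal $\delta$ is *locally Woodin* if it is Woodin in $L[B]$ for some $B\subseteq\delta$ with $V_\delta\subseteq L[B]$. In a premouse $M$ we take $B$ to code $M|\delta$. Such a $\delta$ is a limit of measurable cardinals, but it may be singular.

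**1.2. Notation:** The uniform indiscernibles are $u_1=\omega_1,u_2,\dots$, and $\mathrm{Next}(\alpha,x)$ is the least Silver indiscernible of $L[x]$ above $\alpha$. Thus
$$u_2=\sup_x\mathrm{Next}(\omega_1,x)=\sup_x(\omega_1^+)^{L[x]}.$$
Fix a large regular $\chi$. A *hull* of $P$ is the collapse of $P\cap X$, where $P\in X\prec H_\chi$ and $X$ is countable. A *base* is a subset of an ordinal $\le\omega_1$. Premice are Mitchell–Steel premice over a base.

**1.3. Definition:** A premouse is *small* if none of its initial segments has both a Woodin cardinal $\delta$ and an active proper initial segment of height above $\delta$.

If $\mathcal T$ is a normal tree of limit length on a small premouse, then any $Q$-structure for $\mathcal T$ is an initial segment of $\mathcal M(\mathcal T)^\sharp$, and at most one cofinal branch has one. *Iterable* means iterable by choosing that branch. A tree is *short* if all its $Q$-structures are levels of $L$ over the common part models.

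A *mouse* is a small premouse whose hulls are iterable for countable stacks of countable normal trees. For countable premice and phalanxes, iterability is first order over $HC$. It implies $\omega_1+1$ iterability, since subsets of $\omega_1$ have sharps.

A small passive premouse $P$ is *low* if it satisfies $\mathrm{ZFC}^-$, has a largest cardinal, and for each of its cardinals $\delta$ contains a level $L_\gamma[P|\delta]$ in which $\delta$ is not Woodin.

**1.4. The mouse order.** Fix a countable base. Let $P$ be a countable low mouse and $M$ a countable mouse. Write $P\le M$ if, in their comparison, the $P$ side does not drop and ends with an initial segment of the last model on the $M$ side. Both trees are then short, because each common part model is a cardinal initial segment of a low premouse. For the same reason, a normal tree whose last model is low is short.

A *marked mouse* is a pair $(P,p)$ with $P$ a countable low mouse and $p\in P$. Order marked mice first by $\le$. If the mice are equivalent, compare the images of the marked points in the canonical wellorder of the common last model. Comparison and the Dodd–Jensen lemma [9] give the following.

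(i) This is a prewellordering, and $P'\le P\le M$ implies $P'\le M$.

(ii) If $i:P\to R$ comes from a countable nondropping iteration, then $(P,p)$ is equivalent to $(R,i(p))$. If $P$ merely embeds elementarily into $R$, then $P\le R$.

(iii) Countably many equivalent low mice have a common iterate. In it, equivalent marked points have the same image.

Let $D_M$ be the set of reals coding marked mice $(P,p)$ with $P\le M$, and let $|M|$ be the length of the prewellordering on $D_M$. The set $D_M$, its strict order and its equivalence relation are $\Sigma^1_2$ in a code for $M$. Indeed, each asserts the existence of short trees with wellfounded models, and a premouse that embeds into an initial segment of an iterate of $M$ is itself a mouse.

**1.5. Definition:** $R_{n,m}(a)$ is the least active mouse over $a$ which has, below the critical point of its top extender, $n$ locally Woodin cardinals and $m$ measurable cardinals above these. If it exists, it is unique, is sound, and projects to $a$. The hulls of $R_{n,m}(A)$, for $A\subseteq\omega_1$, have the form $R_{n,m}(A\cap\beta)$.

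Steel and Welch [11] proved that sharps for reals and $u_2=\aleph_2$ give an inner model with a strong cardinal. Their proof relativizes to any real. So under these hypotheses $R_{0,m}(a)$ exists for all $m$ and all countable $a$.

**1.6. The core model.** Work in a model of ZFC with a measurable cardinal $\Omega$, and run the $K^c$ construction over a base $a$.

Suppose it reaches a level that is not small. Let $\mathcal N$ be the first such level, with Woodin cardinal $\delta$. Elementary substructures of $(\mathcal N|\delta)^\sharp$, taken inside $\mathcal N$, show that $\mathcal N|\delta$ has unboundedly many locally Woodin cardinals. So every $R_{n,m}(a)$ exists.

Otherwise $K^c$ is small, hence tame and without Woodin cardinals. The core model $K$ over $a$, of height $\Omega$, then exists and is a mouse. This is the theory of [7], written there for 1-small premice and extended to tame premice in [8]. We use the following standard properties of $K$.

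(i) For countable $a$, a fixed formula with parameter $a$ defines $K|\omega_1$ over $L_{\omega_1}(\mathbb R)$ [7, §6].

(ii) If $j$ is the ultrapower map of a normal measure on some $\mu<\Omega$, then there is a normal tree on $K$ with last model $j(K)$ and iteration map $j\restriction K$ [6].

(iii) If $\Omega'<\Omega$ is measurable, then the core model built at $\Omega'$ is $K|\Omega'$. Cardinals between $a$ and $\Omega$ that are measurable, or locally Woodin, remain so in $K$. The latter is the usual consequence of maximality [5, Theorem 2.3]: the restrictions to $K$ of the witnessing extenders are countably certified, so their initial segments belong to $K$.

(iv) Let $W$ be a soundness witness for $K|\omega_2$, and let $\alpha<\alpha'<\omega_1$ be inaccessible in $K$. Let $F$ be an $(\alpha,\alpha')$-extender over $K$ with $i_F(K|\alpha)=K|\alpha'$. If the phalanx $(W,\mathrm{Ult}(W,F),\alpha')$ is iterable, then $F\restriction\nu\in K$ for all $\nu<\alpha'$.

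Property (iv) is the argument of [7, 8.6]. On comparing $W$ with the phalanx, the hull and definability properties show that $F$ is an initial segment of the first extender used on the main branch of the $W$ side. The initial segment condition then applies.

The conclusion of (iv) would make $\alpha$ Shelah in $K$, so the phalanx is not iterable. By reflection (see the proof of [5, Theorem 2.3]), for every sufficiently large successor cardinal $\theta$ of $W$ there is a countable $\bar P\prec W|\theta$ with $K|\alpha'\subseteq\bar P$ such that $(\bar P,\mathrm{Ult}(\bar P,F),\alpha')$ is not iterable. Call such a $\bar P$ an *obstruction* to $F$.

Finally, suppose $K$ has no locally Woodin cardinal. Then the successor cardinal initial segments of $K$ are low. So are those of $W$, since $K$ embeds elementarily into $W$.

## 2. Covering by $\Sigma^1_2$ sets.

In Sections 2 and 3 we assume $u_2=\aleph_2$.

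**2.1. Lemma:** If $C$ is a boldface $\Pi^1_2$ set and $X\subseteq C$ has size at most $\aleph_1$, then there is a boldface $\Sigma^1_2$ set $Z$ with $X\subseteq Z\subseteq C$.

Proof:

Membership in $C$ can be read off a sharp. So it suffices to cover $\{v^\sharp:v\in X\}$ by a $\Sigma^1_2$ set of sharps. Choose reals $y_k$ with $y_k^\sharp\le_T y_{k+1}$ and
$$\mathrm{Next}(u_1,v\oplus y_k)<\mathrm{Next}(u_1,y_{k+1})\qquad\text{for all }v\in X.$$
By indiscernibility, the same inequalities hold with any $u_l$ in place of $u_1$. Let $y$ code $\langle y_k:k<\omega\rangle$.

*Claim:* Let $v\in X$, and let $\beta<u_{l+1}$ be definable from uniform indiscernibles in some $L[v,y_k]$. Then $\beta=s^{L[y]}(\xi,u_1,\dots,u_l)$ for some term $s$ and some $\xi<\omega_1$.

We use induction on $l$, the case $l=0$ being trivial. For $l>0$,
$$\beta<\mathrm{Next}(u_l,v\oplus y_k)<\mathrm{Next}(u_l,y_{k+1}).$$
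Let $f$ be the $L[y_{k+2}]$-least map of $u_l$ onto the last of these ordinals. The least $\eta$ with $f(\eta)=\beta$ is definable from uniform indiscernibles in $L[v,y_{k+2}]$. Apply the induction hypothesis to $\eta$. This proves the claim.

Let $Z$ consist of the theories $w$ that satisfy the syntactic conditions on a sharp and admit an assignment $t\mapsto(s_t,\xi_t)$, defined on ordinal terms and with each $\xi_t$ countable, such that
$$\text{“}t(c_{\vec\imath})<t'(c_{\vec\jmath})\text{”}\in w\quad\Longrightarrow\quad s_t^{L[y]}(\xi_t,u_{\vec\imath})<s_{t'}^{L[y]}(\xi_{t'},u_{\vec\jmath}).$$
The inequality on the right can be computed from $y^\sharp$ and codes for $\xi_t,\xi_{t'}$. So $Z$ is $\Sigma^1_2(y^\sharp)$.

For $w\in Z$, a descending sequence in the model generated by $w$ along a wellorder would give a descending sequence of ordinals. So $w$ is a sharp. For $v\in X$, the claim gives $t^{L[v]}(u_1,\dots,u_l)=s_t^{L[y]}(\xi_t,u_1,\dots,u_l)$. By indiscernibility this holds for every increasing tuple of uniform indiscernibles, so $v^\sharp\in Z$. $\Box$

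**2.2. Lemma:** $R_{0,m}(A)$ exists for all $m$ and all $A\subseteq\omega_1$.

Proof:

Being a code for some $R_{0,m}(a)$ is a $\Pi^1_2$ property. By 1.5 and 2.1, there is a $\Sigma^1_2(y)$ set $Z$ of such codes that contains a code for each $R_{0,m}(A\cap\beta)$, $\beta<\omega_1$. By Shoenfield absoluteness, uniqueness and homogeneity, $L[y,A\cap\beta]$ contains $R_{0,m}(A\cap\beta)$ and forces it to have a code in $Z$ after $\beta$ is collapsed.

The hulls of $(y,A)^\sharp$ have the form $(y,A\cap\beta)^\sharp$. Hence $L[y,A]$ contains a premouse over $A$ with the corresponding property. Its hulls are mice $R_{0,m}(A\cap\beta)$, so it is $R_{0,m}(A)$. $\Box$

**2.3. Definition:** An *$(n,m)$-background* is an inner model $N$ obtained by iterating the top extender of some $R_{n,m}(A)$ out of the universe, such that $\mathbb R^N=\mathbb R\cap Y$ for some $Y\prec H_\chi$ with $\omega_1\subseteq Y$.

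For such an $N$ we have $\omega_1^N=\omega_1$ and $HC^N\prec HC$. The structures $L_{\omega_1}(\mathbb R)^N$ and $L_{\omega_1}(\mathbb R)$ agree on statements about countable ordinals and reals of $N$. If $P$ is a mouse of size at most $\aleph_1$ in $N$, then it is a mouse in $V$, because each of its hulls embeds into a hull lying in $N$.

**2.4. Lemma:** If $R_{n,m}(A)$ exists for all $A\subseteq\omega_1$, then every $A_0\subseteq\omega_1$ belongs to an $(n,m)$-background.

Proof:

Take a continuous chain $\langle Y_\alpha:\alpha<\omega_1\rangle$ of countable elementary substructures of $H_\chi$, with a wellorder as a predicate. Require that $A_0\in Y_0$ and that every proper initial segment of the chain belongs to the union $Y$. Let $A\subseteq\omega_1$ code $A_0$ and, for each $\alpha$, the least real coding $\mathbb R\cap Y_\alpha$. Then $A\cap\beta\in Y$ for all $\beta<\omega_1$.

Every real of $Y$ belongs to $R_{n,m}(A)$. Conversely, every real of $R_{n,m}(A)$ belongs to a hull $R_{n,m}(A\cap\beta)$, which is a countable element of $Y$. $\Box$

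## 3. Low mice.

We write $M$ both for a countable mouse and for a real coding it.

**3.1. Lemma:** Let $M$ be a countable mouse. Then $|M|<u_2$. Moreover, there is a term $t$ such that $c(v)=t^{L[M,v]}(\omega_1)$ is a countable ordinal for every real $v$, and members of $D_M$ with the same value of $c$ are equivalent.

Proof:

This is the proof of the Kunen–Martin theorem. Let $S\in L[M]$ be the Shoenfield tree on $\omega\times\omega\times\omega_1$ projecting to $\{(w,v):w<v\text{ in }D_M\}$. For a real $v$, define a tree $S_v$ as follows. Its nodes of length $l$ are the sequences $\langle(w_k,f_k):1\le k\le l\rangle$ such that $w_k$ and $f_k$ have length $l-k+1$ and
$$(w_k,\ w_{k-1}\restriction(l-k+1),\ f_k)\in S,\qquad\text{where }w_0=v.$$
Nodes are ordered by coordinatewise extension.

Letting $v$ vary gives a single wellfounded tree in $L[M]$. So the ranks $\rho(v)$ of the trees $S_v$ are bounded by an ordinal $\gamma<(\omega_1^+)^{L[M]}$, definable in $L[M]$ from $\omega_1$. If $(w,v,f)\in[S]$, then prefixing initial segments of $(w,f)$ embeds $S_w$ below a node of $S_v$ of length one. Thus $w<v$ implies $\rho(w)<\rho(v)$, and $|M|\le\gamma$.

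Let $c(v)$ be the image of $\rho(v)$ under the $L[M]$-least injection of $\gamma$ into $\omega_1$. $\Box$

By remarkability, $c(v)=t^{L[M,v]}(\lambda)$ for every Silver indiscernible $\lambda$ of $L[M,v]$.

**3.2. Lemma:** Let $N$ be a background containing a base $a$ and a real $x$, and let $\mu<\Omega'$ be measurable in $N$. Suppose the core model $K$ over $a$, built in $N$ at $\Omega'$, exists and has no locally Woodin cardinal. Then some low initial segment of $K$ has a hull $P_0$ with $|P_0|>(\omega_1^+)^{L[x]}$.

Proof:

Work first in $N$. Let $j$ come from a normal measure on $\mu$, let $\lambda\in(\mu,\Omega')$ be inaccessible, and put $P=K|\lambda^{+K}$. Take the tree given by 1.6(ii). Since $j(\lambda)=\lambda$, each extender on its main branch has either length below $\lambda$ or critical point above $\lambda$. Cut the tree after the extenders of the first kind. This gives a tree on $P$ with last model $j(P)$ and iteration map $j\restriction P$.

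Let $N_0$ be the collapse of a countable elementary substructure of a large $H_\vartheta^N$, chosen in $N$ and containing these objects and $x^\sharp$. Iterate $N_0$ by its measure $\omega_1$ times, obtaining models $N_\alpha$ and maps $j_{\alpha\beta}$. Let $P_\alpha$ be the image of $P$ in $N_\alpha$.

By elementarity, $j_{\alpha,\alpha+1}\restriction P_\alpha$ is the iteration map of a countable normal tree with last model $P_{\alpha+1}$. That tree is short, so it follows the true strategy of $P_\alpha$. Direct limits are taken at limit stages. Hence, by 1.4(ii), the countable stage maps $j_{\alpha\beta}$ preserve the classes of marked mice.

It follows that the ordinals of $P_{\omega_1}$ embed into the prewellordering of $D_{P_0}$. In $N_{\omega_1}$ the image of $\mu$ is $\omega_1$, and the image of $\lambda$ exceeds $(\omega_1^+)^{L[x]}$. $\Box$

**3.3. Lemma:** Let $M$ be a countable mouse, and let $P$ be a low mouse of size $\aleph_1$ over the same base, all of whose hulls are $\le M$. Then there are a real $y$, a structure $Q\in L[y]$ and an elementary $\sigma:P\to Q$ such that every countable elementary substructure of $Q$ embeds elementarily into a countable mouse.

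Proof:

Let $\mathrm{Sat}(\varphi,\alpha_1,\dots,\alpha_k)$ hold if there are $v_1,\dots,v_k\in D_M$, a low mouse $R\le M$ and $r_1,\dots,r_k\in R$ such that $c(v_i)=\alpha_i$, each $v_i$ codes a marked mouse equivalent to $(R,r_i)$, and $R\models\varphi(r_1,\dots,r_k)$.

By 1.4 and 3.1, $\mathrm{Sat}$ is the satisfaction relation of a disjoint family of structures, which we call *components*. There is one for each class of low mice $\le M$, namely the direct limit of that class. An element of a component is named by each ordinal $c(v)$ with $v$ in the corresponding class of marked mice. By 1.4(iii), any countable subset of a component comes from a single countable mouse.

An instance of $\mathrm{Sat}$ asserts the existence of reals $v_i$, and of sharps $(M,v_i)^\sharp$ giving the values $c(v_i)$, subject to a $\Sigma^1_2(M)$ condition. Choose witnesses for the $\aleph_1$ true instances, and use 2.1 to cover their sharps by a $\Sigma^1_2$ set of sharps. This shows that $\mathrm{Sat}$ is $\Sigma^1_2(y)$ in the codes, for some $y\ge_T M$. By Shoenfield absoluteness it is definable from $y$ over $L_{\omega_1}[y]\prec L[y]$. We extend it to all ordinals by the same definition.

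Let $A\subseteq\omega_1$ code $P$, and put $\lambda=\omega_2$. For $p\in P$, a generic enumeration of $P$ in type $\omega$ yields a real $v$ coding $(P,p)$. Let $s(p)<\lambda$ be the least value of $t^{L[M,v]}(\lambda)$ forced by some condition over $L[y,A]$.

*Claim:* If $P\models\varphi(p_1,\dots,p_k)$, then $\mathrm{Sat}(\varphi,s(p_1),\dots,s(p_k))$.

Collapse a countable $X\prec H_\chi$ containing these objects and $(y,A)^\sharp$, and denote images by bars. Then $\bar P\le M$. The ordinal $\bar\lambda$ is a Silver indiscernible for $L[y,\bar A]$, and remains one after $\bar P$ is generically enumerated. Such generics exist in $V$. Hence $\bar s(\bar p_i)=c(v_i)$ for some code $v_i\in D_M$ of $(\bar P,\bar p_i)$, and $\mathrm{Sat}(\varphi,\bar s(\bar p_1),\dots,\bar s(\bar p_k))$ holds. The version of $L[y]$ in the collapse of $X$ is an elementary initial segment of $L[y]$. The claim follows by elementarity.

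Thus $s$ maps $P$ into one component $Q\in L[y]$ of $\mathrm{Sat}\restriction\lambda$, and induces an elementary embedding $\sigma$. Collapsing a countable substructure of $H_\chi$ once more shows that each countable elementary substructure of $Q$ embeds elementarily into a component of $\mathrm{Sat}\restriction\omega_1$, and hence into a countable mouse. $\Box$

For the rest of this section fix $P,Q,\sigma,y$ as in 3.3, with $\omega_1\in P$. A *thread* is a set $B\subseteq\omega_1^{<\omega}$ such that $B\cap\beta^{<\omega}\in P$ for all $\beta<\omega_1$. This notion depends only on $P|\omega_1$. A countable $X\prec H_\chi$ is *suitable* if it contains $P,Q,\sigma$ and $y^\sharp$.

**3.4. Lemma:**

(i) There are at most $\aleph_1$ threads.

(ii) Let $X$ be suitable and $\alpha=X\cap\omega_1$. For each $Z\subseteq\alpha^{<\omega}$ in $P$, there is a unique thread $\hat Z\in X$ with $\hat Z\cap\alpha^{<\omega}=Z$.

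(iii) Let also $X'$ be suitable, with $X\in X'$ and $\alpha'=X'\cap\omega_1$. For each countable $\bar P\prec P$ there is an elementary $\tau:\bar P\to Q$ such that, for all $Z\subseteq\alpha^{<\omega}$ in $\bar P$ and all $b\in(\alpha')^{<\omega}$,
$$Q\models\sigma(b)\in\tau(Z)\quad\Longleftrightarrow\quad b\in\hat Z.$$

Proof:

Write $Q$ and each $\sigma(p)$ as a term of $L[y]$ applied to an increasing tuple of Silver indiscernibles. Let $J$ be the set of indiscernibles used. Write $J$ as a continuous increasing union of countable sets $J_\beta$, where $J_\beta$ contains the indiscernibles used for $Q$ and for all $\sigma(b)$ with $b\in\beta^{<\omega}$. In (ii) and (iii) we make these choices inside $X$, so that $J_\alpha=J\cap X$ and $J_{\alpha'}=J\cap X'$.

The *$\beta$-description* of an expression $r(\nu_1,\dots,\nu_k)$ records the term $r$ and the following data for each $i$. If $\nu_i\in J_\beta$, it records $\nu_i$. Otherwise it records that $\nu_i$ is new, together with the least element of $J_\beta\cup\{\infty\}$ above $\nu_i$. The $\beta$-description of $p\in P$ is that of the expression for $\sigma(p)$.

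*Claim:* Suppose $\beta\le\beta'$, and the $\beta$-description of $r(\vec\nu)$ equals the $\beta'$-description of $r(\vec\nu')$. Then for all $b\in\beta^{<\omega}$,
$$Q\models\sigma(b)\in r(\vec\nu)\quad\Longleftrightarrow\quad Q\models\sigma(b)\in r(\vec\nu').$$

A new entry marked by $\zeta$ lies, in either tuple, in the gap of $J_\beta$ immediately below $\zeta$. So $\vec\nu$ and $\vec\nu'$ have the same position relative to $J_\beta$, and the claim follows by indiscernibility.

Call a description $d$ *persistent* if, for unboundedly many $\beta$, it is the $\beta$-description of some $Z_\beta\subseteq\beta^{<\omega}$ in $P$. By the claim these sets cohere, and their union $B_d$ is a thread.

If $B$ is any thread, then by Fodor's lemma the $\beta$-description of $B\cap\beta^{<\omega}$ is constant on a stationary set. So $B=B_d$ for some $d$. There are at most $\aleph_1$ descriptions, which proves (i).

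For (ii), the $\alpha$-description $d$ of $Z$ belongs to $X$. The set of $\beta$ for which some $Z_\beta$ has $\beta$-description $d$ belongs to $X$ and contains $\alpha$, so it is unbounded. Thus $\hat Z=B_d$ is as required. Two distinct threads in $X$ differ below $\alpha$, which gives uniqueness.

For (iii), let $J'$ be the union of $J_\alpha$ with the indiscernibles used for $\sigma[\bar P]$. Suppose $\nu\in J'\setminus J_\alpha$, and let $\zeta$ be the least element of $J_\alpha\cup\{\infty\}$ above $\nu$. Then $J\cap\zeta$ has no countable cofinal subset. Otherwise $X$ would contain one, whereas $\nu$ lies above all of $J_\alpha\cap\zeta$.

Hence there is an order preserving $e:J'\to J$ which fixes $J_\alpha$ pointwise and sends each such $\nu$ into the interval $(\sup(J_{\alpha'}\cap\zeta),\zeta)$. When $\sigma(p)=r(\vec\nu)$, put $\tau(p)=r(e(\vec\nu))$. Since $e$ fixes the indiscernibles used for $Q$, this defines an elementary embedding into $Q$.

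If $Z$ has $\alpha$-description $d$, then the expression for $\tau(Z)$ has $\alpha'$-description $d$. Choose $\beta\ge\alpha'$ such that $\hat Z\cap\beta^{<\omega}$ has $\beta$-description $d$. The claim, applied to $\alpha'\le\beta$, gives the required equivalence. $\Box$

**3.5. Lemma:** In the situation of 3.4(iii), $\alpha$ and $\alpha'$ are inaccessible in $P$. The rule
$$Z\in F_b\iff b\in\hat Z$$
defines an $(\alpha,\alpha')$-extender $F$ over $P$ with $i_F(P|\alpha)=P|\alpha'$. For every countable $\bar P\prec P$ with $P|\alpha'\subseteq\bar P$, the phalanx $(\bar P,\mathrm{Ult}(\bar P,F),\alpha')$ is iterable.

Proof:

Let $\pi:H\to H'$ be the natural map between the collapses of $X$ and $X'$. By 3.4(ii), each $Z\subseteq\alpha^{<\omega}$ in $P$ belongs to $H$, and $\pi(Z)=\hat Z\cap(\alpha')^{<\omega}$. Since $\alpha=\omega_1^H$, it is regular in $P$. This applies to a club of ordinals, so $\omega_1$ is a limit cardinal in $P$, and both $\alpha$ and $\alpha'$ are inaccessible there.

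The extender $F$ is the restriction to $P$ of the extender derived from $\pi$. Therefore $i_F(P|\alpha)=\pi(P|\alpha)=P|\alpha'$.

Let $\tau$ be given by 3.4(iii), and define
$$\psi([b,f])=\tau(f)(\sigma(b)),$$
where the right side is evaluated in $Q$. By 3.4(iii) and Łoś's theorem, $\psi:\mathrm{Ult}(\bar P,F)\to Q$ is elementary. It agrees with $\sigma$ on $\alpha'$, and hence on $P|\alpha'$.

By 3.3, we may compose both maps with an embedding into one countable mouse $R$. So $\bar P$ and $\mathrm{Ult}(\bar P,F)$ embed elementarily into $R$ by maps that agree below the exchange ordinal. Trees on the phalanx copy to normal trees on $R$, and the strategy of $R$ pulls back. $\Box$

## 4. $u_2=\aleph_2$.

**4.1. Theorem** (ZFC + every subset of $\omega_1$ has a sharp)**:** If $u_2=\aleph_2$, then $R_{n,m}(A)$ exists for all $n,m<\omega$ and all $A\subseteq\omega_1$. In particular, for each $n$, every subset of $\omega_1$ belongs to an inner model with $n$ locally Woodin cardinals and a measurable cardinal above them.

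Proof:

We use induction on $n$. The case $n=0$ is 2.2. Assume the statement for $n$, and fix $m$.

From here on, a background is an $(n,m+4)$-background. By 2.4, every subset of $\omega_1$ lies in one. In a background, let $\mu<\Omega'$ be the first two measurable cardinals, and let $\Omega$ be the last of the $m+4$ measurables provided by 1.5. Between $\Omega'$ and $\Omega$ there are $n$ locally Woodin cardinals, followed by at least $m+1$ measurables.

*Claim 1:* Suppose that a base $a$ belongs to a background $N$ and that $R_{n+1,m}(a)$ does not exist. Then the core model over $a$, built in $N$ at $\Omega'$, exists and has no locally Woodin cardinal.

By 2.3, $R_{n+1,m}(a)$ does not exist in $N$ either. So by 1.6 the core model $K$ of height $\Omega$ exists in $N$. Suppose $K|\Omega'$ had a locally Woodin cardinal. By 1.6(iii), $K$ would have $n+1$ locally Woodin cardinals followed by $m+1$ measurables. Then $R_{n+1,m}(a)$ would be an initial segment of $K$, a contradiction.

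*Claim 2:* $R_{n+1,m}(a)$ exists for every countable base $a$.

Suppose it fails to exist for $a$. All premice in the proof of this claim are over $a$. For a background $N$ containing $a$, let $K^N$ be its core model built at $\Omega'$. By Claim 1 this has no locally Woodin cardinal. By 1.6(i) and 2.3, $K^N|\omega_1$ is the same premouse for all such $N$. We denote it by $K|\omega_1$.

*Subclaim:* The conclusion of 3.3 holds for every low mouse $P$ of size $\aleph_1$.

Choose hulls $P_\beta$, for $\beta<\omega_1$, such that every hull of $P$ embeds elementarily into one of them. By 3.1 and $u_2=\aleph_2$, there is a real $x$ with $(\omega_1^+)^{L[x]}>|P_\beta|$ for all $\beta$. Applying 3.2 in a background containing $a$ and $x$ gives a countable low mouse $M$ with $|M|>|P_\beta|$ for all $\beta$. Then $M\le P_\beta$ is impossible, so $P_\beta\le M$. By 1.4 every hull of $P$ is $\le M$, and 3.3 applies. This proves the subclaim.

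In any background containing $a$, collapse an elementary substructure of size $\aleph_1$ of a low initial segment of $K^N$ that contains $\omega_1+1$. The subclaim and 3.4(i) show that $K|\omega_1$ has at most $\aleph_1$ threads. Enumerate them as $\vec B=\langle B_\xi:\xi<\omega_1\rangle$, and now fix a background $N$ containing $a$ and $\vec B$.

For $\alpha<\alpha'<\omega_1$, define $F^{\alpha\alpha'}\in N$ by
$$Z\in F^{\alpha\alpha'}_b\iff\exists\xi<\alpha\ \big(B_\xi\cap\alpha^{<\omega}=Z\text{ and }b\in B_\xi\big).$$
Work in $N$, with $W$ as in 1.6(iv) for $K^N$. Choose a sufficiently large successor cardinal $\theta$ of $W$. Whenever $F^{\alpha\alpha'}$ is an extender of the kind described in 1.6(iv), choose an obstruction to it inside $W|\theta$. Let $P$ be the collapse of an elementary substructure of $W|\theta$ of size $\aleph_1$ that includes $\omega_1+1$ and all the chosen obstructions.

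In $V$, the structure $P$ is a low mouse with $P|\omega_1=K|\omega_1$. Since $HC^N\prec HC$, the chosen obstructions still give noniterable phalanxes in $V$.

Apply the subclaim to $P$, and choose suitable $X\in X'$ containing $\vec B$. Let $\alpha=X\cap\omega_1$ and $\alpha'=X'\cap\omega_1$. The threads in $X$ are exactly the $B_\xi$ with $\xi<\alpha$, so the extender of 3.5 is $F^{\alpha\alpha'}$. It is of the kind described in 1.6(iv), and therefore has an obstruction $\bar P\prec P$. But by 3.5 the phalanx $(\bar P,\mathrm{Ult}(\bar P,F^{\alpha\alpha'}),\alpha')$ is iterable. This contradiction proves Claim 2.

*Claim 3:* $R_{n+1,m}(A)$ exists for every $A\subseteq\omega_1$.

Suppose it fails to exist for $A$. By Claim 2, $R_\beta=R_{n+1,m}(A\cap\beta)$ exists for each $\beta<\omega_1$. By 3.1, choose a real $x$ with $(\omega_1^+)^{L[x]}>|R_\beta|$ for all $\beta$. Take a background containing $A$ and $x$. By Claim 1 and 3.2, its core model over $A$ has a low initial segment $P$ with a hull $P_0$, over some $A\cap\beta$, such that $|P_0|>|R_\beta|$.

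Thus $P_0\le R_\beta$ fails. In their comparison, the $R_\beta$ side therefore does not drop, and it ends with an initial segment of the last model on the $P_0$ side. That initial segment has the first order property defining $R_{n+1,m}$. Pulling back along the $P_0$ side, we find that $P_0$ has a proper initial segment with this property. So does $P$, by elementarity. The least such segment is $R_{n+1,m}(A)$, a contradiction.

This completes the induction. Iterating the top extender of $R_{n,1}(A)$ out of the universe gives the required inner model. $\Box$

**4.2. Corollaries:** Assume $u_2=\aleph_2$.

(i) Boldface $\Pi^1_2$ determinacy holds.

(ii) There is a transitive set model of ZFC with a Woodin cardinal in which boldface $\Pi^1_2$ determinacy holds. So the hypotheses of 4.1 are strictly stronger, in consistency strength, than a Woodin cardinal.

(iii) Sharps for subsets of $\omega_1$ need not be assumed in 4.1, (i) or (ii), provided that every real has a sharp and every function from $\omega_1$ to $\omega_1$ is bounded on a club by a canonical function.

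Proof:

For a real $z$, let $\delta$ be the locally Woodin cardinal of $R=R_{1,0}(z)$. Then $\delta$ is Woodin in $L[R|\delta]$, and this model has only countably many subsets of $\delta$. So $V$ contains a generic $g$ for collapsing $\delta$ over it. By a theorem of Woodin (see [4]), $\Delta^1_2(z)$ determinacy holds in $L[R|\delta][g]$. Complementary $\Sigma^1_2(z)$ definitions in $V$ remain complementary there, and winning strategies remain winning in $V$, by Shoenfield absoluteness. Hence boldface $\Delta^1_2$ determinacy holds. By a theorem of Martin (see [3]), this gives (i).

For (ii), let $\kappa$ be the critical point of the top extender of $R$. Inside $R|\kappa$, every real belongs to a hull of $(R|\delta)^\sharp$, so the preceding argument gives boldface $\Pi^1_2$ determinacy there. The model $L_\kappa[R|\delta]$ has the same reals as $R|\kappa$, and so is as required.

For (iii), note that 2.1 uses only sharps for reals. Given $A\subseteq\omega_1$, cover codes for the sets $(A\cap\beta)^\sharp$ by a $\Sigma^1_2(y)$ set $Z$ of codes for sharps. Let $f(\beta)<\omega_1$ be such that $L_{f(\beta)}[y,A\cap\beta]$ contains $(A\cap\beta)^\sharp$, together with a name for a witness that it has a code in $Z$.

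Choose $\gamma<\omega_2$ such that $L_\gamma[y,A]\models\mathrm{ZFC}^-$ and the canonical function for $\gamma$ dominates $f$ on a club. Then the hulls of $L_\gamma[y,A]$ contain such witnesses. So $L_\gamma[y,A]$ contains a set whose hulls are the sets $(A\cap\beta)^\sharp$, and this set is $A^\sharp$. $\Box$

**4.3. Remark:** For comparison, here is what the known consistency proof needs. Suppose $\delta$ is inaccessible and locally Woodin, as witnessed by $B$, and that $B^\sharp$ exists. Shelah's iteration for saturating the nonstationary ideal, computed in $L[B]$, is $\delta$-c.c. in $V$. So $V[G]$ and $L[B][G]$ have the same $H(\omega_2)$. Woodin's proof of [12, Theorem 3.17] uses saturation only in an inner model that contains $\mathcal P(\omega_1)$ and has a sharp. It therefore gives the hypotheses of 4.1 in $V[G]$.

Such cardinals $\delta$ occur below any Woodin cardinal that lies below a measurable, and each is a limit of locally Woodin cardinals. The strength of $u_2=\aleph_2$ in our ambient theory thus lies between every finite number of locally Woodin cardinals and one inaccessible locally Woodin cardinal with a sharp. We do not determine it exactly, and we do not know whether sharps for reals alone suffice for 4.2(i).
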